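\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Dehn twists and the linear independence of link quasimorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
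The Floer theory of configurations of $k$ points on the two-sphere yields a two-parameter family of Hofer-Lipschitz quasimorphisms on its Hamiltonian group. These satisfy a continuum of linear relations on autonomous maps, and it has been asked whether such relations hold on the whole group. We show that none does: the entire family is linearly independent.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $S^2$ be the two-sphere with a round area form $\omega$ of total area $1$, and let $\Ham(S^2)$ be its group of Hamiltonian diffeomorphisms. Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS} associated a homogeneous quasimorphism on $\Ham(S^2)$ to each monotone collection of disjoint circles. These \emph{link quasimorphisms} are Lagrangian counterparts of the homogenized spectral invariants of periodic Floer homology \cite{CGHS}. Their construction builds on \cite{MS} and \cite{PS1}. Whether there are linear relations among them is a question that arises in the work of Buhovsky, Feuerstein, Polterovich and Shelukhin \cite{BFPS} and of Serraille and Trifa \cite{ST}. This article proves that there are none. The main tool is a finite-dimensional deformation that loosely resembles the one by which Lee and Taubes \cite{LT} compute periodic Floer homology. The theorem is stated in Section \ref{sec:1b}, after a description of the objects involved.

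\subsection{Link quasimorphisms}\label{sec:1a}

\subsubsection*{The links:}
Write $S^2=\C\cup\{\infty\}$ with coordinate $\zeta$, and put $z=|\zeta|^2/(1+|\zeta|^2)$. The disk $\{z\le s\}$ has area $s$. An \emph{area coordinate} is the composition of $z$ with an element of $\Ham(S^2)$.

A \emph{type} is a pair $Z=(k,B)$ such that either $(k,B)=(1,\frac12)$, or $k\ge2$ and $\frac1{k+1}\le B<\frac12$. Its \emph{heights} are the numbers
\[
z_j=B+(j-1)C,\quad 1\le j\le k,\qquad\text{where } C=\frac{1-2B}{k-1}.
\]
When $k=1$ take $C=B$. We write $s\in Z$ if $s$ is a height of $Z$, and we set
\[
\eta=\tfrac12(B-C)\ge0 .
\]
A \emph{link of type $Z$} consists of the level circles $L_1,\dots,L_k$ of an area coordinate at the values $z_1,\dots,z_k$.

\subsubsection*{The quasimorphisms:}
A link $L$ of type $Z$ is $\eta$-monotone in the sense of \cite{CGHMSS}, and so has a spectral invariant $c_L$. The homogenization of $c_L$ is a homogeneous quasimorphism
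\[
\mu_{k,B}\colon\Ham(S^2)\to\R
\]
that depends only on the type and is Lipschitz for Hofer's metric. Every link quasimorphism of \cite{CGHMSS} is one of these, because such a quasimorphism depends only on $k$ and $\eta$. The case $\mu_{1,1/2}$ is the quasimorphism of Entov and Polterovich \cite{EP}.

\subsubsection*{Autonomous maps:}
If $\varphi$ is the time-one map of $h(z)$, then
\begin{equation}\label{eq:aut}
\mu_{k,B}(\varphi)=\frac1k\sum_{j=1}^k h(z_j)-\int_0^1h .
\end{equation}
This formula shows that the link quasimorphisms span an infinite-dimensional space, but its right hand sides obey many linear relations. For example, if $\frac13\le B<\frac12$, then
\begin{equation}\label{eq:rB}
r_B=3\mu_{3,B}-2\mu_{2,B}-\mu_{1,1/2}
\end{equation}
vanishes on every such $\varphi$. Section 4.2 of \cite{BFPS} shows that a combination with this property vanishes on all autonomous Hamiltonian diffeomorphisms, and leaves open whether it can be non-zero. Serraille and Trifa \cite{ST} show that $r_B$ also vanishes on the stabilizer of the equator. They conclude that there are non-trivial linear relations among the link quasimorphisms, or else the space of equators has infinite Hofer diameter.

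\subsection{The independence theorem}\label{sec:1b}

\begin{thm}\label{thm:main}
The quasimorphisms $\mu_{k,B}$, with $(k,B)$ ranging over all types, are linearly independent on $\Ham(S^2)$.
\end{thm}

The first corollary is immediate from this and \cite{BFPS}.

\begin{cor}
Every non-trivial linear relation among the right hand sides of \eqref{eq:aut} defines a non-zero quasimorphism that vanishes on all autonomous maps. In particular, no $r_B$ is zero, and the $r_B$ with $\frac13\le B<\frac12$ are linearly independent.
\end{cor}

There are no non-linear relations either.

\begin{cor}
If $\mu_1,\dots,\mu_n$ are link quasimorphisms of distinct types, then $(\mu_1,\dots,\mu_n)$ maps $\Ham(S^2)$ onto $\R^n$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main} there are $\varphi_1,\dots,\varphi_n$ for which the matrix $(\mu_i(\varphi_j))$ is invertible. Let $\varphi_j^t$, $t\in\R$, be the flow of a $1$-periodic Hamiltonian with time-one map $\varphi_j$. Evaluating the $\mu_i$ on $\varphi_1^{t_1}\cdots\varphi_n^{t_n}$ gives a continuous map of $\R^n$ at bounded distance from a linear isomorphism. Such a map is onto by Brouwer's theorem.
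\end{proof}

\noindent\textit{Remarks.}
(1) Polterovich and Shelukhin \cite{PS2} have recently proved that the space of equators has infinite Hofer diameter. The two alternatives in \cite{ST} do not exclude each other, so that statement does not decide whether relations exist. Theorem \ref{thm:main} and \cite{ST} give another proof of it, which we do not count among the results of this article.

(2) We know of no earlier determination of the linear relations among the $\mu_{k,B}$. Because of \cite{BFPS}, a proof of Theorem \ref{thm:main} has to evaluate these quasimorphisms on non-autonomous maps.

\subsubsection*{Proving the independence theorem.}
Lee and Taubes \cite{LT} realize a set of periodic orbits of total degree $k$ as the zero locus of a section of a line bundle that has degree $k$ on the fiber. They then vary a parameter that multiplies the area form in the Seiberg-Witten equations. When the parameter is large, the solutions behave like $k$ points moved by the map. The homology does not depend on the map, and in high degree it is computed by the reducible solutions, thus by a linear problem.

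Section \ref{sec:3} uses a loosely analogous deformation on the projective space of sections of $\mathcal O(k)$, where the extra parameter $\eta$ can be accommodated. We deform the K\"ahler form of $k$ point particles to the Fubini-Study form of the linear system. Along the deformation, the Hamiltonian of a Dehn twist decreases to that of a linear circle action. It follows that composing with a Dehn twist increases each $\mu_{k,B}$ by at least its value on the twist. For periodic Floer homology, an inequality of this kind follows from the ball packing estimate that Edtmair and Hutchings \cite{EH} obtain with the help of \cite{LT}. The isomorphism theorem of \cite{LT} itself is not invoked here.

Section \ref{sec:4} gives two upper bounds for the value of $\mu_{k,B}$ on a product of two link-preserving maps. Section \ref{sec:5} uses the lantern relation to construct products for which these bounds are sharp. Section \ref{sec:6} then perturbs such a product in a way that is detected by exactly one member of a given finite set of link quasimorphisms.

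\subsection{Notation and conventions}

Hamiltonians are smooth, may depend on time, and need not have mean zero. The flow of $H$ is $\varphi_H^t$. We write $s_+=\max(s,0)$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Floer homology has complex coefficients, and its differential lowers the action. In Section \ref{sec:3}, $c_0$ denotes a constant that depends only on the type and may grow from line to line.

\section{Floer theory on the space of sections}\label{sec:2}

This section collects the known results that are used below. Fix a type $Z=(k,B)$.

\subsection{Formal properties}\label{sec:2a}

Let $\cG=\Ham(S^2)\times\R$. A Hamiltonian $H$ defines the element
\[
[H]=\Big(\varphi^1_H,\ \int_0^1\!\!\int_{S^2}H_t\,\omega\,dt\Big)\in\cG .
\]
A product $[H][H']$ is represented by a concatenation, and also by $H_t+H'_t\circ(\varphi_H^t)^{-1}$. Define $m_Z\colon\cG\to\R$ by $m_Z(\varphi,s)=k(\mu_{k,B}(\varphi)+s)$. Theorems 1.13 and 7.6 of \cite{CGHMSS} give the following.

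\begin{lemma}\label{lem:formal}
\begin{itemize}
\item[(1)] The function $m_Z$ is a homogeneous quasimorphism. In particular it is conjugation invariant, and additive on commuting elements.
\item[(2)] If $H\le H'$, then $m_Z(g[H])\le m_Z(g[H'])$ for all $g\in\cG$. Hence $|m_Z(g[H])-m_Z(g)|\le k\sup|H|$.
\item[(3)] For each link of type $Z$,
\[
\sum_j\int_0^1\min_{L_j}H_t\,dt\le m_Z([H])\le\sum_j\int_0^1\max_{L_j}H_t\,dt .
\]
\end{itemize}
\end{lemma}

Call $g\in\cG$ \emph{adapted} to a link if $g=[H]$ with each $H_t$ constant on each circle of the link. Products of adapted elements are adapted, and $m_Z$ is additive on them by item (3).

\subsection{K\"ahler forms}\label{sec:2b}

Let $X=\Sym^k(S^2)$. This is the projective space of non-zero polynomials $p=\sum_{i=0}^kp_i\zeta^i$, a polynomial being identified with its roots $\zeta_1,\dots,\zeta_k$. Let $\Delta\subset X$ be the zero divisor of the discriminant, and let $\omega_k$ be the form on $X\setminus\Delta$ induced by the product form on $(S^2)^k$. For a Hamiltonian $H$ on $S^2$, put $\Sym H=\sum_jH(\zeta_j)$. Set
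\[
\kappa=1+2\eta(k-1)=(k+1)B .
\]
A \emph{potential} is a function $v$ of non-zero polynomials that obeys $v(cp)=v(p)+\kappa\log|c|^2$ for $c\in\C^*$. It defines a current $dd^cv$ on $X$. The potential
\begin{equation}\label{eq:u}
u(p)=\log|p_k|^2+\sum_j\log(1+|\zeta_j|^2)+\eta\log|\Disc p|^2
\end{equation}
has $dd^cu=\omega_k+\eta[\Delta]$.

\begin{defn}
Let $K\subset X\setminus\Delta$ be compact. A K\"ahler form $\Omega$ on $X$ is \emph{$K$-admissible} if $\Omega=dd^c\tilde u$ for a smooth potential $\tilde u$ that equals $u$ near $K$.
\end{defn}

Such forms exist for every $K$; compare \cite{Pe}, and see Lemma \ref{lem:deform} below. By Stokes' theorem, a $2$-chain $\Sigma$ with boundary in $K$ has
\begin{equation}\label{eq:area}
\int_\Sigma\Omega=\int_\Sigma\omega_k+\eta\,(\Delta\cdot\Sigma).
\end{equation}

\subsection{Spectral invariants}\label{sec:2c}

A link $L$ of type $Z$ defines a torus $\bL=L_1\times\dots\times L_k\subset X\setminus\Delta$. Suppose that $\bL\subset K$ and that $\Omega$ is $K$-admissible. The group $H_2(X,\bL)$ has a basis indexed by the components of $S^2\setminus L$. Each basis element has Maslov index $2$, and has $\Omega$-area $B$ by \eqref{eq:area}. Thus $\bL$ is monotone. Its disk potential is computed in \cite{CGHMSS}:
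\[
W=y_1+y_2/y_1+\dots+y_k/y_{k-1}+1/y_k .
\]
The trivial local system is a critical point of $W$, so the quantum homology $QH(\bL)$ is a non-zero algebra over $\C[q,q^{-1}]$. Here $q$ stands for a disk class of Maslov index $2$. Let $\ell(a;F)$ denote the spectral invariant of $a\in QH(\bL)$ and a Hamiltonian $F$ on $X$. Three facts are needed.

\smallskip\noindent\textbf{[A]} (\cite{LZ}.) The number $\ell(a;F)$ is monotone in $F$. It depends only on the class of the flow of $F$ in the universal cover of $\Ham(X,\Omega)$ and on the mean value of $F$, and adding a constant to $F$ adds that constant to $\ell$. It obeys $\ell(cqa;F)=\ell(a;F)-B$ for $c\in\C^*$, and for a concatenation,
\[
\ell(aa';F\sharp F')\le\ell(a';F)+\ell(a;F').
\]
If $F_t=c(t)$ on $\bL$, then $\ell(1;F)=\int_0^1c(t)\,dt$.

\smallskip\noindent\textbf{[B]} (Section 7 of \cite{CGHMSS}.) Let $H$ be a Hamiltonian on $S^2$. If $K$ is large enough, $\Omega$ is $K$-admissible, and $\hat H$ is a Hamiltonian on $X$ that equals $\Sym H$ near $K$, then
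\[
\ell(1;\hat H)=k\,c_L(H).
\]
The choices of $\Omega$ and $\hat H$ play no role. Indeed, the complex that defines $c_L$ is the Floer complex of $\bL$ and its image, filtered by the right hand side of \eqref{eq:area}. Recall also that $m_Z([H])=\lim\frac kn c_L(H^{\sharp n})$.

\smallskip\noindent\textbf{[C]} (\cite{Ch}, \cite{BC}.) Let $\xi_j\in QH(\bL)$ be the class of the hypersurface in $\bL$ on which the $j$'th coordinate is a fixed generic point of $L_j$. Multiplication by $\xi_j$ on a Floer complex of $\bL$ counts the strips of index $1$, each weighted by the intersection number of its boundary with this hypersurface. Moreover
\[
\xi_j^2=\pm\tfrac12\,(y_j\partial_{y_j})^2W(1,\dots,1)\,q=\pm q .
\]

\section{Deforming a twist to a linear circle action}\label{sec:3}

\subsection{The twist inequality}

Keep the type $Z$ fixed. The goal of this section is the next proposition.

\begin{prop}\label{prop:twist}
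Let $h$ be a smooth convex function on $[0,1]$. Suppose that $\varepsilon\ge0$ and that $n_1\le\dots\le n_k$ are integers with
\begin{equation}\label{eq:support}
h(y)\ge h(z_j)+n_j(y-z_j)-\varepsilon\qquad\text{for all $j$ and all $y\in[0,1]$.}
\end{equation}
Let $z'$ be an area coordinate and put $T=[h(z')]$. Then for all $g\in\cG$,
\[
m_Z(gT)\ge m_Z(g)+m_Z(T)-k\varepsilon .
\]
\end{prop}

By conjugation invariance the factor $T$ can occupy any position in a word. Write $M=m_Z(T)=\sum_jh(z_j)$. The proposition rests on the following lemma, which is proved in Section \ref{sec:3b}.

\begin{lemma}\label{lem:deform}
Given a compact set $K\subset X\setminus\Delta$ and $\delta>0$, there are a $K$-admissible form $\Omega$ and smooth functions $\hat H\ge\hat G$ on $X$ such that:
\begin{itemize}
\item[(1)] $\hat H=\Sym h(z)$ near $K$;
\item[(2)] the $\Omega$-flow of $\hat G$ is a loop whose $(k+1)$-fold iterate is contractible;
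\item[(3)] the mean value of $\hat G$ is at least $M-k\varepsilon-2\delta$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:twist}]
After a conjugation we may assume that $z'=z$. Write $g=[F]$, and let $n$ be a multiple of $k+1$. Take $K$ so large that [B] applies to $F^{\sharp n}$ and to $(h(z)\sharp F)^{\sharp n}$. Let $\hat F$ equal $\Sym F$ near $K$, and apply the lemma. Loops are central in the universal cover of $\Ham(X,\Omega)$, so [A] gives
\[
\ell\big(1;(\hat H\sharp\hat F)^{\sharp n}\big)\ge\ell\big(1;(\hat G\sharp\hat F)^{\sharp n}\big)\ge\ell\big(1;\hat F^{\sharp n}\big)+n(M-k\varepsilon-2\delta).
\]
Use [B], divide by $n$, and let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:deform}}\label{sec:3b}

The proof has three parts. It uses two familiar devices from K\"ahler geometry: a path of potentials is viewed as a form on a product with a cylinder, as in \cite{Do}, and is glued to a toric model by taking a maximum, as in \cite{WN}.

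\subsubsection*{Part 1. Two families of potentials.}
Put $\xi=\log|\zeta|^2$. Fix $s_0>0$ with $s_0\max h''<4$. For $s<s_0$ define
\begin{equation}\label{eq:rho}
\rho_s(\xi)=\max_{y\in[0,1]}\big(\xi y-y\log y-(1-y)\log(1-y)+s\,h(y)\big).
\end{equation}
This function is convex in $(\xi,s)$. The maximum occurs at the solution $y$ of
\[
|\zeta|^2=\frac{y}{1-y}\,e^{-sh'(y)} .
\]
It follows that $\rho_0=\log(1+|\zeta|^2)$, that $\rho_s-\rho_0$ extends smoothly to $S^2$, that $dd^c\rho_s$ is an area form, and that $\partial_s\rho_s|_{s=0}=h(z)$.

For $0\le i\le k$ set $w_i=-\sum_{j>i}n_j$. This is a convex sequence of integers. Put $c=M-k\varepsilon-\delta+B\sum_iw_i$, and define
\[
u_s(p)=u(p)+\sum_j(\rho_s-\rho_0)(\zeta_j),\qquad
v_s(p)=\kappa\log\sum_ie^{-sw_i}|p_i|^2+cs .
\]

Let $Y$ be the cylinder $\{\sigma\in\C/i\Z : s=\operatorname{Re}\sigma<s_0\}$. Both $u_s+\delta e^s$ and $v_s+\delta e^s$ are strictly plurisubharmonic on $X\times Y$, in the sense that their $dd^c$ locally dominates a K\"ahler form. For $v_s$, the reason is that $dd^cv_s$ is semi-positive on $X\times Y$ and positive along $X$. The same reason applies to $\sum_j\rho_s(\zeta_j)$ on $(S^2)^k\times Y$. The property descends under the finite map to $X\times Y$, and it survives the addition of the plurisubharmonic term $\eta\log|\Disc p|^2$.

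\subsubsection*{Part 2. Comparing the families.}
This part proves that
\begin{equation}\label{eq:compare}
u_{-S}-v_{-S}\le c_0-\delta S\qquad\text{on $X$, for all $S\ge0$.}
\end{equation}
It is enough to consider monic $p$ with distinct non-zero roots. Order the roots so that the numbers $\xi_j=\log|\zeta_j|^2$ are non-decreasing. Choose $z_1'\le\dots\le z_k'$ so that $z_j'$ maximizes $\xi_jy-Sh(y)$ on $[0,1]$, and put $y_j=z'_j+2\eta(j-1)$. Since $\log|\Disc p|^2\le2\sum_j(j-1)\xi_j+c_0$, formulas \eqref{eq:u} and \eqref{eq:rho} give
\[
u_{-S}(p)\le\sum_j\xi_jy_j-S\sum_jh(z_j')+c_0 .
\]
Note that $z_j+2\eta(j-1)=jB$. Therefore \eqref{eq:support} gives
\[
\sum_jh(z_j')\ge M-k\varepsilon+\sum_jn_j(y_j-jB).
\]
Set $y_0=0$ and $y_{k+1}=\kappa$. The numbers $t_i=(y_{i+1}-y_i)/\kappa$ are non-negative and sum to $1$. With $N_i=\sum_{j>i}\xi_j$, summation by parts yields
\[
\sum_j\xi_jy_j=\kappa\sum_it_iN_i,\qquad\sum_jn_jy_j=-\kappa\sum_it_iw_i,\qquad\sum_jjn_j=-\sum_iw_i .
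\]
Combining the last three displays, we find
\begin{equation}\label{eq:trop}
u_{-S}(p)\le\kappa\max_i(N_i+Sw_i)-(c+\delta)S+c_0 .
\end{equation}

The Mahler measure of a polynomial of degree $k$ is comparable to its largest coefficient. Applied to $p(e^{\xi/2}\zeta)$, this says that for every $\xi\in\R$,
\[
\max_i(N_i+i\xi)=\sum_j\max(\xi,\xi_j)\le\max_i(\log|p_i|^2+i\xi)+c_0 .
\]
Hence $N_i-c_0$ lies below the concave envelope of $i\mapsto\log|p_i|^2$. As $w_i$ is convex in $i$, we obtain
\[
\max_i(N_i+Sw_i)\le\max_i(\log|p_i|^2+Sw_i)+c_0 .
\]
Together with \eqref{eq:trop}, this proves \eqref{eq:compare}.

\subsubsection*{Part 3. The deformation.}
Choose $R$ so that $u_0>v_0-R$ on $K$. Then use \eqref{eq:compare} to choose $S>0$ so that $u_{-S}<v_{-S}-R-1$ on $X$. The function
\[
U=\max(u_s,v_s-R)+\delta e^s
\]
is continuous and strictly plurisubharmonic on $X\times Y$. It equals $u_s+\delta e^s$ near $K\times\{s=0\}$, and $v_s-R+\delta e^s$ near $X\times\{s=-S\}$, so it is smooth near these two compact sets.

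Richberg's theorem states that a continuous strictly plurisubharmonic function can be smoothed, keeping it strictly plurisubharmonic and unchanged near a compact set near which it is already smooth. The smoothing is done chart by chart, and so applies to potentials; see \cite{Ri} and Chapter 3 of \cite{CE}. Smooth $U$ in this way, and average the result over the rotations of $Y$. Call the outcome $\tilde U$.

The form $dd^c\tilde U$ is K\"ahler on $X\times Y$. Its restriction $\Omega$ to the fiber over $\sigma=0$ is $K$-admissible. The function $\Phi=\partial_s\tilde U$ is globally defined. Because $\tilde U$ does not depend on $\operatorname{Im}\sigma$, we have $\bar\partial\Phi=2\bar\partial\partial_\sigma\tilde U$, which says that the gradient of $\Phi$ is a positive multiple of $\partial_s$. Let $e$ be the lift of $\partial_s$ that is orthogonal to the fibers. Its flow maps fibers to fibers symplectically, and $\Phi$ increases along it because $\langle\partial_s,e\rangle=|e|^2$. So there is a symplectomorphism $\iota$ from $(X,\Omega)$ to the fiber over $\sigma=-S$ with $\Phi|_{\sigma=0}\ge\Phi\circ\iota$.

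Set $\hat H=\Phi|_{\sigma=0}-\delta$ and $\hat G=\Phi\circ\iota-\delta$. Item (1) holds because $\partial_su_s|_{s=0}=\Sym h(z)$. In the coordinates $p_i'=e^{Sw_i/2}p_i$, the fiber over $-S$ carries the Fubini-Study form for which a line has area $\kappa$. On this fiber
\[
\Phi=c+\delta e^{-S}-\sum_iw_i\,\frac{\kappa|p_i'|^2}{|p'|^2}.
\]
Each function $\kappa|p'_i|^2/|p'|^2$ generates a linear circle action of period $1$, and has mean value $\kappa/(k+1)=B$. The $w_i$ are integers and $\pi_1(PU(k+1))=\Z/(k+1)$, which gives item (2). Item (3) follows from the definition of $c$. \qed

\section{Upper bounds from a pair of links}\label{sec:4}

\subsection{Grids}

Let $(\alpha_1,\dots,\alpha_k)$ and $(\beta_1,\dots,\beta_k)$ be links of type $Z$. Write $D(\alpha_j)$ and $D(\beta_j)$ for the nested disks of area $z_j$ that they bound.

\begin{defn}
The two links form a \emph{grid} if some diffeomorphism from $S^2$ to the unit sphere in $\R^3$ carries each $D(\alpha_j)$ to $\{X_1\le z_j-\frac12\}$ and each $D(\beta_j)$ to $\{X_2\le z_j-\frac12\}$.
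\end{defn}

In a grid, $\alpha_i$ meets $\beta_j$ once in each of the hemispheres $\pm X_3>0$. The circles cut the sphere into rectangles and four bigons. Put
\[
x_j=\area\big(D(\alpha_j)\setminus D(\beta_j)\big).
\]
For $i<l$, the annulus between $\alpha_i$ and $\alpha_l$ meets the annulus between $\beta_i$ and $\beta_l$ in two squares. Let $s_{il}$ be the larger of their areas.

\begin{prop}\label{prop:upper}
Suppose that the links form a grid, that $f\in\cG$ is adapted to the first, and that $g\in\cG$ is adapted to the second.
\begin{itemize}
\item[(1)] We have $m_Z(fg)\le m_Z(f)+m_Z(g)+\sum_ix_i$.
\item[(2)] Fix $j$. Let $E$ be a number with $E\le x_j$, and with $E\le\eta+z_l-z_i-s_{il}$ whenever $i<l$ and $j\in\{i,l\}$. Then
\[
m_Z(fg)\le m_Z(f)+m_Z(g)+\sum_ix_i+B-2E .
\]
\end{itemize}
\end{prop}

Item (2) comes from replacing the unit by another invertible class. Kislev and Shelukhin \cite{KS} use Seidel elements in a similar way to bound spectral norms.

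\subsection{Proof of Proposition \ref{prop:upper}}

The proof has four parts.

\subsubsection*{Part 1. The setting.}
Let $\bL$ and $\bL'$ be the tori of the two links. For $w\in S^2$, let $V_w\subset X$ be the hyperplane of configurations that contain $w$, and write $n_w$ for the intersection number with $V_w$. Choose one point $w$ in each region of the grid. Let $o$ be the one in $D(\alpha_1)\cap D(\beta_1)$, and let $o'$ be the one outside $D(\alpha_k)\cup D(\beta_k)$. Choose a Hamiltonian $\Psi$ whose flow fixes $o$ and $o'$ and carries $\alpha_j$ to $\beta_j$ at time one, for all $j$.

Take $K$ large, $\Omega$ admissible, and $\hat\Psi$ equal to $\Sym\Psi$ near $K$. Write $\hat\Psi^-$ for the Hamiltonian $-\hat\Psi_{1-t}$ of the reversed isotopy. The Floer complex of $\hat\Psi$ is generated by capped points of $\bL\cap\bL'$, and a strip lowers the action by its $\Omega$-area. The complex of $\hat\Psi^-$ is the dual one, with the actions negated.

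We use generic compatible almost complex structures that agree with the complex structure of $X$ near $\Delta$ and near the chosen $V_w$. These divisors miss $\bL$ and $\bL'$, so regularity can be achieved by perturbing elsewhere. A holomorphic curve whose boundary misses one of the divisors has non-negative intersection number with it. In particular the domain of a holomorphic strip, that is, the $2$-chain on $S^2$ with multiplicities $n_w$, is non-negative.

\subsubsection*{Part 2. The unit.}
Let $\zeta$ now be a coordinate with its zero at $o$ and its pole at $o'$. Essential circles in the cylinder $S^2\setminus\{o,o'\}$ have canonical gradings with respect to $(d\zeta/\zeta)^2$, in the sense of \cite{Se}. If two such circles cross at exactly two points, these points have cohomological degrees $0$ and $1$. Each $\alpha_i$ can be moved to any other through circles transverse to the $\beta_j$, and vice versa. So all crossings in one hemisphere, the \emph{front}, have degree $0$, and all those in the other, the \emph{back}, have degree $1$. For $y\in\bL\cap\bL'$, let $|y|$ be the number of its points in the back. Let $\theta$ consist of the front points $\theta_j\in\alpha_j\cap\beta_j$, and let $\theta^\dagger$ consist of the corresponding back points.

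The form $(\bigwedge_jd\zeta_j/\zeta_j)^{2}$ descends to a meromorphic section of $K_X^{2}$. It has no zeros, a simple pole along $\Delta$, and double poles along $V_o$ and $V_{o'}$. Therefore a strip $\Sigma$ from $\theta$ to $y$ has index
\begin{equation}\label{eq:index}
|y|+\Delta\cdot\Sigma+2n_o(\Sigma)+2n_{o'}(\Sigma).
\end{equation}

The unit is represented by the continuation cycle. This counts holomorphic disks of index $0$ that have one boundary puncture, asymptotic to a point $y$, and whose boundary moves along the isotopy from $\bL$ to $\bL'$. That isotopy preserves the gradings and misses $\Delta\cup V_o\cup V_{o'}$. So the index of such a disk is again \eqref{eq:index}, and all four terms are non-negative. Hence they all vanish. Since the disk misses $\Delta$, it lifts to $(S^2)^k$, and so $y$ has one point in each $\alpha_j\cap\beta_j$. Since $|y|=0$, we get $y=\theta$. Thus the unit is represented by a multiple of $\theta$.

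In the same way, the unit for $\hat\Psi^-$ is represented by a multiple of $\theta^\dagger$. The $k$ bigons $D(\alpha_j)\setminus D(\beta_j)$, taken in succession, give a strip of index $k$ from $\theta$ to $\theta^\dagger$. By \eqref{eq:index} and \eqref{eq:area} its area is $\sum_ix_i$. If $A$ and $A^\dagger$ are the actions of the two unit cycles, we conclude that
\begin{equation}\label{eq:unit}
\ell(1;\hat\Psi)+\ell(1;\hat\Psi^-)\le A+A^\dagger=\sum_ix_i .
\end{equation}

\subsubsection*{Part 3. Strips that leave $\theta$.}
Consider a holomorphic strip of index $1$ from $\theta$ to $y$, with domain $D\ge0$. Lipshitz's formula \cite{Li} expresses its index as
\begin{equation}\label{eq:lip}
1=e(D)+\sum_{p\in\theta}\bar n_p+\sum_{p\in y}\bar n_p .
\end{equation}
Here $\bar n_p$ is the average of the four multiplicities of $D$ at $p$. The Euler measure $e(D)$ is half the sum of the multiplicities of the four bigon regions.

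At each crossing in the back, the alternating sum of the four multiplicities is $0$, unless the crossing belongs to $y$. In that case it is $\pm1$, with a sign that does not depend on the crossing. Summing over the back shows that the alternating sum of the multiplicities of the four bigons is $\pm|y|$. Hence $e(D)\ge|y|/2$. Let $d$ be the number of points of $\theta$ that are not in $y$. Each of the $2d$ corners of $D$ has $\bar n_p\ge\frac14$, so \eqref{eq:lip} gives
\[
1\ge\tfrac12\big(|y|+d\big)+2\sum_{p\in\theta\cap y}\bar n_p .
\]
Now $d\ne0$, because strips from $\theta$ to itself have even index. If $d=1$, then $|y|=1$. It follows that $(d,|y|)$ is $(1,1)$ or $(2,0)$, and that $D$ vanishes near each point of $\theta\cap y$.

Suppose that the strip has non-zero weight in the count that defines multiplication by $\xi_j$ in [C]. Then $\theta_j\notin y$. For otherwise $D$ has no corner on $\alpha_j$, so $\partial D$ has constant multiplicity along $\alpha_j$, and this multiplicity is zero near $\theta_j$. Two cases remain.
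\begin{itemize}
\item The point $y$ is obtained by moving $\theta_j$ to the back. The bigon $D(\alpha_j)\setminus D(\beta_j)$ is then the domain of a strip of index $1$ from $\theta$ to $y$, whose area is $x_j$.
\item The point $y$ is obtained by replacing $\theta_i$ and $\theta_l$ with the front points of $\alpha_i\cap\beta_l$ and $\alpha_l\cap\beta_i$, where $i<l$ and $j\in\{i,l\}$. Remove the front square from the annulus between $\alpha_i$ and $\alpha_l$. The remaining rectangle is the domain of a strip of index $1$ from $\theta$ to $y$. By \eqref{eq:index} this strip has intersection number $1$ with $\Delta$, so its area is at least $\eta+z_l-z_i-s_{il}$.
\end{itemize}
By monotonicity, strips with the same ends and index have the same area. So every strip of non-zero weight has area at least $E$, and $\ell(\xi_j;\hat\Psi)\le A-E$. The same argument applies to $\hat\Psi^-$, with the links exchanged and the hemispheres exchanged. Therefore
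\begin{equation}\label{eq:xi}
\ell(\xi_j;\hat\Psi)+\ell(\xi_j;\hat\Psi^-)\le\sum_ix_i-2E .
\end{equation}

\subsubsection*{Part 4. Iteration.}
Put $\psi=[\Psi]$ and write $g=\psi g'\psi^{-1}$, where $g'$ is adapted to the first link. Then $(fg)^n=(f\psi g'\psi^{-1})^n$. Take $K$ large enough for [B] to apply to this word, and use the triangle inequality in [A], assigning the unit to each letter. The letters $f$ and $g'$ contribute $m_Z(f)$ and $m_Z(g)$. By \eqref{eq:unit}, the invariant $\ell(1;\cdot)$ of the word is at most $n(m_Z(f)+m_Z(g)+\sum_ix_i)$. This proves item (1).

For item (2), assign $\xi_j$ instead to the letters $\psi^{\pm1}$. The product of all the classes is $\xi_j^{2n}=\pm q^n$, whose spectral invariant is that of the unit minus $nB$. Now apply \eqref{eq:xi}. \qed

\section{Constructing the test maps}\label{sec:5}

Let $\cS$ be a finite set of types. Let $B$ be the least area parameter that occurs in $\cS$, and let $Z_*=(k,B)$ be the type in $\cS$ with this $B$ and the largest $k$. Assume throughout this section that $k\ge3$. From now on $C$ and $\eta$ refer to $Z_*$. Put
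\[
z_*=B+C\le\tfrac12 .
\]
Any other type in $\cS$ with the same $B$ has its second height above $z_*$. Therefore
\begin{equation}\label{eq:larger}
\text{if $(k',B')\in\cS\setminus\{Z_*\}$ has $z_*$ as a height, then $B'>B$.}
\end{equation}
Choose $\epsilon>0$ so that $2\epsilon<C$ and so that $B+2\epsilon<B'$ for all $B'$ as in \eqref{eq:larger}. Set
\[
x=\tfrac12B+\epsilon .
\]
Then $x<B<2x<z_*$. Choose $r\in(0,\epsilon)$ so that $z_*$ is the only height of a type in $\cS$ that lies within $2r$ of $z_*$. For a type $Z$ put
\[
S_Z=\sum_{s\in Z}\big(x-|s-z_*|\big)_+,\qquad g_Z(y)=\sum_{s\in Z}(y-s)_+ .
\]

We fix a system of curves on the unit sphere and let the area form depend on a small parameter $\delta$. Each form has total area $1$, so Moser's theorem identifies it with $\omega$. The functions $m_Z$ do not depend on the identification. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\delta$.

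\subsection{Curves and area forms}\label{sec:5a}

\subsubsection*{Part 1. The circles.}
Orient the unit sphere, and put $a=X_1+\frac12$ and $b=X_2+\frac12$. Let $\cH$ consist of the heights of all types in $\cS$, together with $z_*\pm r$ and $z_*\pm\frac r2$. For $s\in\cH$ define
\[
\alpha_s=\{a=s\},\quad D(\alpha_s)=\{a\le s\},\qquad\beta_s=\{b=s\},\quad D(\beta_s)=\{b\le s\}.
\]
Write $\alpha$ and $\beta$ for the circles with $s=z_*$, and set
\[
P=\{a<z_*<b\},\quad Q=\{b<z_*<a\},\quad\cN=\{|b-z_*|\le\tfrac r2\},\quad\cN'=\{|b-z_*|\le r\}.
\]

A thin regular neighborhood $\cP$ of $\alpha\cup\beta$ is a sphere with four holes. Let $\partial_1,\dots,\partial_4\subset\cP$ be parallel to its boundary components. All Dehn twists below have the handedness of the twist generated by a convex function of an area coordinate. The lantern relation (Proposition 5.1 of \cite{FM}) says that
\begin{equation}\label{eq:lantern}
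T_\beta T_\alpha=T_{\partial_1}T_{\partial_2}T_{\partial_3}T_{\partial_4}T_\gamma^{-1}
\end{equation}
in the compactly supported mapping class group of $\cP$. Here $\gamma\subset\cP$ is the band sum of the boundary curves that face $P$ and $Q$, along a band through a certain one of the two points of $\alpha\cap\beta$. Call this point $p_*$. Let $D(\gamma)$ be the disk bounded by $\gamma$ that contains $p_*$.

\subsubsection*{Part 2. The area forms.}
The square $0\le a,b\le1$ has one lift to each hemisphere $\pm X_3>0$. Define a probability measure $\nu$ as the sum of two pieces.
\begin{itemize}
\item On both lifts, put the measure $\frac12|da|$ on the part of the diagonal $a=b$ where $|a-z_*|\ge x$.
\item On the lift that contains $p_*$, put the measure $x^{-1}|da\,db|$ on the blocks $[z_*-x,z_*]\times[z_*,z_*+x]$ and $[z_*,z_*+x]\times[z_*-x,z_*]$.
\end{itemize}
Both $a$ and $b$ push $\nu$ forward to Lebesgue measure on $[0,1]$.

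Choose a smooth $2$-form $\omega_0\ge0$ that gives the same mass as $\nu$ to each component of the complement of the circles $\alpha_s,\beta_s$. Require that $\omega_0$ vanish on $\cP$. Require also that on $P\cup Q$ it be positive exactly on two open rectangles $P_0$ and $Q_0$, obtained by slightly shrinking the blocks. Choose an area form $\varsigma$ of total area $1$ for which each $D(\alpha_s)$ and $D(\beta_s)$ has area $s$. Set
\[
\omega_\delta=(1-\delta)\,\omega_0+\delta\varsigma,\qquad0<\delta<\tfrac12 .
\]
For each $Z\in\cS$, the circles $\alpha_s$ and $\beta_s$ with $s\in Z$ are two links of type $Z$ for $\omega_\delta$, and they form a grid. The definition of $\nu$ gives
\begin{equation}\label{eq:tent}
\area\big(D(\alpha_s)\setminus D(\beta_s)\big)=\big(x-|s-z_*|\big)_++o(1).
\end{equation}
Also, let $I$ be an interval of length $l$ with one end at $z_*$ and the other in $\cH$. Then $I\times I$ misses the interiors of the blocks, so each of its two lifts has area at most
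\begin{equation}\label{eq:square}
\tfrac12(l-x)_++o(1).
\end{equation}

\subsubsection*{Part 3. A circle of area $B$ in $D(\gamma)$.}
The rectangles $P_0\setminus\cN'$ and $Q_0\setminus\cN'$ have total $\omega_0$-area $2(x-r)>B$. Take a circle in each of them. Join the two circles by a narrow band through $p_*$ that lies in $P_0\cup Q_0\cup\inte\cN$ and meets no $\alpha_s$ other than $\alpha$. We can arrange that the resulting circle $\Gamma$ bounds a disk of $\omega_0$-area $B$, is transverse to the $\alpha_s$, and misses all points of $\alpha_s\cap\beta_{s'}$. Choose $\gamma$ in its isotopy class so that this disk lies in the interior of $D(\gamma)$.

\begin{lemma}\label{lem:gain}
There are functions $F,G,H_0\ge0$ and a number $\vartheta>0$, all independent of $\delta$, with the following properties for small $\delta$.
\begin{itemize}
\item[(1)] $F$ vanishes on each $\alpha_s$. Also $G$ vanishes on each $\beta_s$ and near $\cN'$.
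\item[(2)] $H_0$ is supported in the interior of $D(\gamma)$, and $m_{Z_*}([H_0])\ge\vartheta$.
\item[(3)] If $\Lambda\ge0$ is a function with $\Lambda\ge r/3$ on $\cN$, then $[F][G+\Lambda]$ is represented by a Hamiltonian that is everywhere at least $H_0$.
\end{itemize}
\end{lemma}

\begin{proof}
The compact set $\Gamma\setminus\inte\cN$ lies in $P_0\cup Q_0$. It meets the $\alpha_s$ in finitely many points, none of which is in $\cN'$ or on a circle $\beta_s$. Let $G\ge0$ obey (1) and be positive at these points. Let $F_0\ge0$ have compact support in $P_0\cup Q_0$, vanish on each $\alpha_s$, and be positive on the rest of $\Gamma\setminus\inte\cN$. Let $G_1$ be the sum of $G$ and a continuous function with values in $[0,r/3]$ that is positive exactly on $\inte\cN$. Then $G+\Lambda\ge G_1$, and $F_0+G_1>0$ on $\Gamma$.

Put $F=\tau F_0$ with $\tau>0$. On the support of $F_0$ we have $\omega_\delta\ge\frac12\omega_0>0$. So $\varphi_F^t$ tends uniformly to the identity as $\tau\to0$, uniformly in $\delta$ and in $t\in[0,1]$. For one small $\tau$, there are thus a neighborhood $\mathcal U$ of $\Gamma$ and $\vartheta>0$, independent of $\delta$, such that
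\[
F+(G+\Lambda)\circ(\varphi_F^t)^{-1}\ge\tau F_0+G_1\circ(\varphi^t_F)^{-1}\ge\vartheta\qquad\text{on }\mathcal U .
\]
Let $H_0$ take values in $[0,\vartheta]$, equal $\vartheta$ near $\Gamma$, and have support in $\mathcal U\cap\inte D(\gamma)$. This gives (3). For small $\delta$, a circle close to $\Gamma$ bounds a disk of $\omega_\delta$-area $B$, and so belongs to a link of type $Z_*$. Item (2) now follows from Lemma \ref{lem:formal}(3).
\end{proof}

\subsection{Dehn twists and the lantern relation}\label{sec:5b}

Choose a disk bounded by each of the seven curves in \eqref{eq:lantern}. For $\alpha,\beta,\gamma$ take $D(\alpha),D(\beta),D(\gamma)$. For $\partial_1,\partial_2,\partial_3$ take the disks inside $P$, $Q$ and $D(\alpha)\cap D(\beta)$, and for $\partial_4$ the disk that contains $\alpha\cup\beta$. Up to $o(1)$, the areas of these seven disks are, in order,
\begin{equation}\label{eq:areas}
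z_*,\quad z_*,\quad2x;\qquad x,\quad x,\quad z_*-x,\quad z_*+x .
\end{equation}

Give each curve a thin collar in $\cP$, with coordinates $(p,t)\in[-2p_0,2p_0]\times\R/\Z$ in which $\varsigma=dp\wedge dt$ and the disk is $\{p\le0\}$. The collar of $\gamma$ should miss the support of $H_0$. The collar of $\alpha$ should miss the other $\alpha_s$, and likewise for $\beta$. Fix a smooth convex function $\chi$ on $\R$ that equals $(-p)_+$ where $|p|\ge p_0$.

Suppose that the disk of one of the curves has $\omega_\delta$-area $y$. Choose an area coordinate $z'$ for $\omega_\delta$ that equals $y+\delta p$ on the collar, and define the \emph{twist} about the curve to be
\[
T=\big[\delta\chi\big((z'-y)/\delta\big)\big]\in\cG .
\]
For $\alpha$ and $\beta$, use area coordinates $a_\delta$ and $b_\delta$ that equal $s$ on each $\alpha_s$ and on each $\beta_s$, respectively.

The diffeomorphism underlying $T$ is a Dehn twist supported in the collar, and it does not depend on $\delta$. The Hamiltonian of $T$ is uniformly within $o(1)$ of $(y-z')_+$. So Lemma \ref{lem:formal} and Proposition \ref{prop:twist}, with each $n_j\in\{-1,0\}$, give
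\begin{equation}\label{eq:drop}
m_Z(T)=g_Z(y)+o(1),\qquad m_Z(gT)\ge m_Z(g)+m_Z(T)-o(1),
\end{equation}
where the error is independent of $g\in\cG$.

\begin{lemma}\label{lem:lantern}
Let $Z\in\cS$, and let $H$ be $0$ or $H_0$. Then
\[
m_Z(T_\alpha[H]T_\beta)\ge m_Z(T_\alpha)+m_Z(T_\beta)+S_Z-g_Z(2x)+m_Z([H])-o(1).
\]
\end{lemma}

\begin{proof}
Define $\Theta\in\cG$ by $T_\beta T_\alpha=\Theta\,T_{\partial_1}T_{\partial_2}T_{\partial_3}T_{\partial_4}T_\gamma^{-1}$. The diffeomorphism underlying $\Theta$ does not depend on $\delta$. By \eqref{eq:lantern} and Moser's theorem, it is joined to the identity by a $\varsigma$-preserving isotopy with compact support in $\inte\cP$. This isotopy is generated by a Hamiltonian $J$ on $(S^2,\varsigma)$ that is locally constant off $\cP$. Since $\omega_\delta=\delta\varsigma$ on $\cP$, the same isotopy is generated for $\omega_\delta$ by $\delta J$.

The $\R$-component of a twist is $\frac12y^2+o(1)$. By \eqref{eq:areas} and the identity
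\[
2z_*^2+(2x)^2=2x^2+(z_*-x)^2+(z_*+x)^2,
\]
the $\R$-component of $\Theta$ is $o(1)$. Hence $\Theta$ is represented by a Hamiltonian that is uniformly $o(1)$.

The element $T_\alpha[H]T_\beta$ is conjugate to $T_\beta T_\alpha[H]$. Remove $\Theta$ by Lemma \ref{lem:formal}(2), and remove the four twists $T_{\partial_i}$ by \eqref{eq:drop}. What remains is the product of the commuting elements $T_\gamma^{-1}$ and $[H]$. Thus
\[
m_Z(T_\alpha[H]T_\beta)\ge2g_Z(x)+g_Z(z_*-x)+g_Z(z_*+x)-g_Z(2x)+m_Z([H])-o(1).
\]
Finally, $g_Z(x)=0$ and $g_Z(z_*-x)+g_Z(z_*+x)=2g_Z(z_*)+S_Z$.
\end{proof}

\subsection{The test maps}\label{sec:5c}

We need one more circle. Let $\tilde\beta\subset\inte\cN'$ be the lift to the sphere of a graph $b=\phi(a)$. Take $\phi$ to be a constant slightly below $z_*+r$ where $a<z_*$, and a constant slightly above $z_*-r$ where $a>z_*$, except for a transition that takes place within $\cP$. Passing from $\beta$ to $\tilde\beta$ adds $\omega_0$-area nearly $r$ to the disk inside $P$, and removes nearly $r$ inside $Q$. So for each small $\delta$ we can choose $\tilde\beta$ such that
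\begin{equation}\label{eq:lowered}
\area D(\tilde\beta)=z_*,\qquad\area\big(D(\alpha)\setminus D(\tilde\beta)\big)=x-r+o(1).
\end{equation}
The circle $\tilde\beta$ is isotopic to $\beta$ in $\cN'$ through circles transverse to the $\alpha_s$. So if $z_*\in Z$, replacing $\beta$ by $\tilde\beta$ in the grid of type $Z$ gives another grid. Call the new second link the \emph{modified link}.

Let $h_1$ be a smooth convex function that equals
\[
(z_*-r-y)_++(z_*+r-y)_+
\]
outside tiny neighborhoods of $y=z_*\pm r$. These neighborhoods are chosen after $\delta$, $b_\delta$ and $\tilde\beta$. Put $R=[h_1(b_\delta)]$. When $\delta$ and the neighborhoods are small enough, $R$ has the following properties for all $Z\in\cS$.

\begin{itemize}
\item[\textbf{[R1]}] $R=[\Lambda]\,T_\beta^2$, where $\Lambda\ge0$ is a function of $b_\delta$, with $\Lambda\ge r/3$ on $\cN$, and with support disjoint from that of $G$.
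\item[\textbf{[R2]}] $m_Z(gR)\ge m_Z(g)+m_Z(R)$ for all $g\in\cG$.
\item[\textbf{[R3]}] $m_Z(R)-2m_Z(T_\beta)$ is $0$ if $z_*\notin Z$, and is $r+o(1)$ if $z_*\in Z$.
\item[\textbf{[R4]}] If $z_*\in Z$, then $R$ is adapted both to the link $(\beta_s)_{s\in Z}$ and to the modified link.
\end{itemize}

For [R1] and [R3], note that before smoothing $\Lambda$ is $(r-|b_\delta-z_*|)_+$. Smoothing raises it near $z_*\pm r$, and lowers it by $o(1)$ near $z_*$. For [R2], note that $h_1$ has integer slope at each height of $Z$, so that Proposition \ref{prop:twist} applies with $\varepsilon=0$. For [R4], take the neighborhoods so small that $\beta$ and $\tilde\beta$ lie in an open annulus on which $h_1'(b_\delta)=-1$. The diffeomorphism underlying $R$ is the identity on this annulus. So $R$ commutes with an area-preserving diffeomorphism that is supported in the annulus and carries $\beta$ to $\tilde\beta$.

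\begin{defn}
For an integer $N\ge0$, the \emph{test maps} are
\[
w_N=T_\alpha\,[F]\,[G]\,R^N\,T_\beta^2,\qquad w_N'=T_\alpha\,[F]\,[G]\,R^{N+1}.
\]
\end{defn}

\section{The proof of Theorem \ref{thm:main}}\label{sec:6}

\subsection{Evaluating on the test maps}

Keep the notation of Section \ref{sec:5}. By [R1] and Lemma \ref{lem:formal}(2),
\[
d_Z(N):=m_Z(w_N')-m_Z(w_N)\ge0\qquad\text{for all }Z\in\cS .
\]

\begin{prop}\label{prop:test}
Let $Z\in\cS$. The following hold, with error terms $o(1)$ that are independent of $N$.
\begin{itemize}
\item[(1)] If $z_*\notin Z$, then $d_Z(N)\to0$ as $N\to\infty$, for each fixed small $\delta$.
\item[(2)] If $z_*\in Z$ and $Z\ne Z_*$, then $d_Z(N)\le o(1)$.
\item[(3)] $d_{Z_*}(N)\ge\vartheta-o(1)$.
\end{itemize}
\end{prop}

\begin{proof}
(1) Put $e_N=m_Z(T_\alpha[F][G]R^N)-Nm_Z(R)$. This sequence is non-decreasing by [R2]. It is bounded because $m_Z$ is a homogeneous quasimorphism. Since $z_*\notin Z$, the convex function that defines $T_\beta$ has integer slope at each height of $Z$. So Proposition \ref{prop:twist} applies to $T_\beta$ with $\varepsilon=0$. With [R3] this gives
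\[
m_Z(w_N)\ge e_N+(N+1)m_Z(R).
\]
Therefore $d_Z(N)\le e_{N+1}-e_N$, which tends to $0$.

\smallskip
For the other two items, set
\[
A_N=m_Z(T_\alpha)+Nm_Z(R)+2m_Z(T_\beta).
\]
The element $T_\alpha[F]$ is adapted to the link $(\alpha_s)_{s\in Z}$. The element $[G]$ is adapted to $(\beta_s)_{s\in Z}$ and to the modified link. Also $m_Z([F])=m_Z([G])=0$. These statements follow from Lemma \ref{lem:gain}(1).

\smallskip
(2) By \eqref{eq:larger} and the choice of $\epsilon$, all heights of $Z$ exceed $2x$. Thus $g_Z(2x)=0$. From $w_N$ remove $[F]$ and $[G]$ by monotonicity, $R^N$ by [R2], and one factor $T_\beta$ by \eqref{eq:drop}. Then Lemma \ref{lem:lantern} with $H=0$ gives
\[
m_Z(w_N)\ge A_N+S_Z-o(1).
\]
Now apply Proposition \ref{prop:upper}(1) to $f=T_\alpha[F]$ and $g=[G]R^{N+1}$, using the modified link as [R4] allows. By \eqref{eq:tent} and \eqref{eq:lowered}, $\sum_ix_i=S_Z-r+o(1)$. By [R3], $m_Z(f)+m_Z(g)=A_N+r+o(1)$. Hence
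\[
m_Z(w'_N)\le A_N+S_Z+o(1).
\]

\smallskip
(3) Let $Z=Z_*$. Apply Proposition \ref{prop:upper}(2) to $f=T_\alpha[F]$ and $g=[G]R^NT_\beta^2$, using the unmodified link and $j=2$. By \eqref{eq:tent}, $x_2=x+o(1)$. If $2\in\{i,l\}$, then \eqref{eq:square} and $z_l-z_i\ge C$ give
\begin{align*}
\eta+z_l-z_i-s_{il}&\ge\eta+C-\tfrac12(C-x)_+-o(1)\\
&=\tfrac12B+\tfrac12\min(C,x)-o(1)\ \ge\ x-o(1).
\end{align*}
The last step uses $2\epsilon<C$, and also $2\epsilon\le x$, which holds because $2\epsilon<C\le B$. So we may take $E=x-o(1)$. Since $B-2x=-2\epsilon$,
\begin{equation}\label{eq:top1}
m_Z(w_N)\le A_N+S_Z-2\epsilon+o(1).
\end{equation}

On the other hand, [R1] gives $w_N'=T_\alpha[F][G+\Lambda]T_\beta^2R^N$. Replace $[F][G+\Lambda]$ by $[H_0]$, using Lemma \ref{lem:gain}(3) and monotonicity. Remove $R^N$ and one factor $T_\beta$ as before. The only height of $Z_*$ below $2x$ is $B$, so $g_Z(2x)=2\epsilon$. Lemma \ref{lem:lantern} with $H=H_0$, together with Lemma \ref{lem:gain}(2), now gives
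\begin{equation}\label{eq:top2}
m_Z(w_N')\ge A_N+S_Z-2\epsilon+\vartheta-o(1).
\end{equation}
Item (3) follows from \eqref{eq:top1} and \eqref{eq:top2}.
\end{proof}

\subsection{Conclusion}

Suppose that the theorem is false. Then there are a non-empty finite set $\cS$ of types and non-zero real numbers $c_Z$ such that $\sum_{Z\in\cS}c_Zk_Z\mu_Z=0$, where $k_Z$ is the number of heights of $Z$. By \eqref{eq:aut},
\[
\sum_Zc_Z\sum_{s\in Z}h(s)=\Big(\sum_Zc_Zk_Z\Big)\int_0^1h\qquad\text{for all smooth }h .
\]
The left side is given by a finitely supported measure and the right side by a multiple of Lebesgue measure, so both sides vanish. This has two consequences.

First, $\sum_Zc_Zk_Z=0$, and so $\sum_Zc_Zm_Z=0$ on all of $\cG$.

Second, no height belongs to just one type in $\cS$. Let $B$ be the least area parameter in $\cS$. The types in $\cS$ that have $B$ as a height are those with area parameter $B$, so there are at least two of them. Then $B<\frac12$, each of them has $k\ge2$, and one of them has $k\ge3$. Thus Section \ref{sec:5} applies to $\cS$.

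Evaluate the relation $\sum_Zc_Zm_Z=0$ on $w_N'$ and on $w_N$, and subtract. This gives
\[
|c_{Z_*}|\,d_{Z_*}(N)\le\sum_{Z\ne Z_*}|c_Z|\,d_Z(N).
\]
Let $N\to\infty$ and then $\delta\to0$. Proposition \ref{prop:test} yields $|c_{Z_*}|\,\vartheta\le0$. This is impossible, because $c_{Z_*}\ne0$ and $\vartheta>0$. \qed

\end{document}
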